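\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\word}[1]{\textbf{#1}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{zb}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Int}{Int}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\op}{\mathrm{op}}

\title{Total positivity and shellability for oriented matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
He, Simpson and Xie proved that the totally nonnegative matroid Schubert variety of a real linear space is a shellable regular CW ball. We remove the hypothesis of realizability. The totally nonnegative Schubert space of any oriented matroid is a regular CW ball, and it is shellable exactly when the boundary of the associated matroid polytope is. It was an open problem whether this boundary is always shellable. We construct an oriented matroid for which it is not.
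\end{abstract}

\maketitle

\section{Introduction}

\subsection{Oriented matroids}
An oriented matroid $M$ on a finite set $E$ is a system of sign vectors, called \word{covectors}, modeled on the sign patterns of the vectors in a subspace $V\subset\R^E$. It is \word{realizable} if it comes from such a subspace. A recurring question is which facts about convex polytopes survive without realizability.

The faces of the cone $V\cap\R^E_{\ge0}$ generalize to the \word{acyclic flats} of $M$, which are the zero sets of the nonnegative covectors. Under inclusion they form the \word{Las Vergnas face lattice} $\cL$. Both $\cL$ and its opposite $\cL^{\op}$ are face lattices of regular CW spheres, and the sphere of $\cL^{\op}$ is always shellable \cite[Theorem 4.3.5]{BLSWZ}. The sphere of $\cL$ is the boundary of the \word{matroid polytope} of $M$, in the sense of oriented matroid theory. For realizable $M$ it bounds a convex polytope, so it is shellable \cite{BM71}. Whether it is shellable in general, or equivalently whether $\cL^{\op}$ is always CL-shellable, has been an open problem; see \cite[Remark 4.5]{HSX}.

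\subsection{Total positivity}
The totally nonnegative flag varieties of Lusztig \cite{Lus} are regular CW complexes homeomorphic to closed balls \cite{GKL,BH}. He, Simpson and Xie \cite{HSX} found a matroidal counterpart. The \word{matroid Schubert variety} of $V\subset\R^E$ is the closure of $V$ in $(\PP^1_\R)^E$ \cite{AB}, and its \word{totally nonnegative part} $\cY_V$ is the analytic closure of $V\cap\R_{\ge0}^E$. They prove that $\cY_V$ is a regular CW ball with one cell for each interval of $\cL$ \cite[Theorem 1.1]{HSX}, and that this complex is shellable \cite[Lemma 4.4, Corollary 5.1]{HSX}.

Their shelling is assembled from shellings of a polytope and its polar. In this paper we decide, for both regularity and shellability, whether realizability is needed.

\subsection{Main results}
Let $M$ be any oriented matroid on $E$. For $y\in[-\infty,\infty]^E$ and $0\le t<\infty$, let $s_t(y)$ be the sign vector that records the signs of the coordinates with $|y_e|>t$ and is zero elsewhere. Consider the points $y$ such that every $s_t(y)$ is a covector. Their image in $(\PP^1_\R)^E$ is the \word{Schubert space} $Y_M$. Those that lie in $[0,\infty]^E$ form the \word{totally nonnegative Schubert space}
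\[
\cY_M=\big\{y\in[0,\infty]^E:\ \{e: y_e\le t\}\in\cL\text{ for all }0\le t<\infty\big\}.
\]
For sets $F\subset G\subset E$, put
\[
Y^\circ_{FG}=Y_M\cap(0^F\times\R_{\ne0}^{G\setminus F}\times\infty^{E\setminus G}),\qquad
\cY^\circ_{FG}=\cY_M\cap(0^F\times\R_{>0}^{G\setminus F}\times\infty^{E\setminus G}),
\]
and let $\cY_{FG}$ be the closure of $\cY_{FG}^\circ$. Our first result extends the regularity theorem to every oriented matroid, and gives a criterion for shellability.

\begin{thm}\label{main}
Let $M$ be an oriented matroid with Las Vergnas face lattice $\cL$.
\begin{enumerate}
\item The stratum $\cY_{FG}^\circ$ is nonempty exactly when $F,G\in\cL$. It is then a connected component of $Y^\circ_{FG}$, semi-algebraically homeomorphic to $\R_{>0}^{\rk G-\rk F}$.
\item For $F\subset G$ in $\cL$, the set $\cY_{FG}$ is the disjoint union of the $\cY^\circ_{F'G'}$ with $F\subset F'\subset G'\subset G$.
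\item With these cells, each nonempty $\cY_{FG}$, and in particular $\cY_M$, is a regular CW complex homeomorphic to a closed ball.
\item If $V$ realizes $M$, there is a homeomorphism $\cY_M\to\cY_V$ that preserves which coordinates are $0$ and which are $\infty$.
\item The complex $\cY_M$ is shellable if and only if $\cL^{\op}$ is CL-shellable.
\end{enumerate}
\end{thm}

Our second and principal result answers the open problem above in the negative.

\begin{thm}\label{counter}
For every $r\ge16\binom{60}{12}+60$ there is an acyclic oriented matroid $M$ of rank $r$ such that $\cL^{\op}$ is not CL-shellable. Consequently, neither $\cY_M$ nor the boundary of the matroid polytope of $M$ is shellable.
\end{thm}

\begin{cor}\label{dual}
There is an oriented matroid whose pseudosphere arrangement cuts the sphere into a shellable cell complex with a non-shellable dual complex.
\end{cor}

We now place these results among earlier ones. The definition of $Y_M$ follows known models. Its finite part is the real Bergman fan \cite{Cel}, and the strata $\cY^\circ_{FG}$ are positive Bergman fans, which Ardila, Klivans and Williams \cite{AKW} described by order complexes. Olarte, Rinc\'on and Smith \cite{ORS} prove regularity for real tropical linear spaces, a setting that includes the finite part of $Y_M$. Jiang and Li model real matroid Schubert varieties by quotients of zonotopes, and their model makes sense for any oriented matroid \cite{Jia24,Jia25}. Given this background, parts (1)--(3) of Theorem \ref{main} follow quickly from the sphericity of $\cL$; compare \cite[Remark 4.6]{HSX}. Part (4) is proved directly, so we recover the regularity of $\cY_V$. The ``if'' direction of (5) is the argument of \cite[Lemma 4.4]{HSX}.

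The substance of the paper is Theorem \ref{counter}. We start from a uniform oriented matroid with an element that bounds no simplicial region. The first such example is due to Richter-Gebert \cite{Ric}, and smaller ones are due to Bokowski--Rohlfs \cite{BR} and Hall \cite{Hall}. Hall used his to show that large cross-polytopes are not extendably shellable. Recently, Gu and Knauer \cite{GK} disproved the Las Vergnas simplex conjecture by taking parallel connections of it at the special element, an operation that we use as well.

In such an example, every vertex on the positive side of the special element lies between two others on a line. We apply Lawrence's construction, which Billera and Munson \cite{BM84} used to produce a matroid polytope with no polar. It turns these collinear triples into quadrilateral faces, which constrain any shelling. Gluing five copies forbids one relative order of $60$ distinguished facets. A final gluing forbids all of their orders.

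\begin{zb}
Let $V\subset\R^3$ be the plane $x_3=x_1+x_2$. The acyclic flats are $\emptyset$, $\{1\}$, $\{2\}$ and $E$. Inside $[0,\infty]^3$, the space $\cY_V$ is given by $y_3=y_1+y_2$, and $\cY_M$ by $y_3=\max(y_1,y_2)$. Each is a square, whose nine cells correspond to the nine intervals of $\cL$.
\end{zb}

\section{Oriented matroids and posets}
We collect the results that we use. Our general reference is \cite{BLSWZ}.

\subsection{}
We write $X(e)$ for the coordinates of a sign vector $X$, and $X^0$ for its zero set. The sign vector of $v\in\R^E$ is $s(v)$. The composition $X\circ Y$ agrees with $X$ where $X$ is nonzero, and with $Y$ elsewhere. Sign vectors are ordered coordinatewise by $0<+$ and $0<-$.

The set $\cC(M)$ of covectors is closed under negation and composition. The zero sets of covectors are the \word{flats} of a matroid, with rank function $\rk$. The \word{cocircuits} are the minimal nonzero covectors, and the \word{topes} are the maximal covectors. We call $M$ \word{acyclic} if $+^E$ is a covector. Deleting elements restricts the covectors, and the contraction $M/L$ consists of the covectors that vanish on $L$. We use the following standard facts without comment.
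\begin{itemize}
\item If $X$ is a cocircuit, the covectors that vanish on $X^0$ are $0$ and $\pm X$.
\item Every sign vector on a basis extends to a covector, and only the zero covector vanishes on a basis.
\item Covectors are orthogonal to signed circuits: if $X(e)C(e)=+$ for some $e$, then $X(f)C(f)=-$ for some $f$.
\item Oriented matroids of rank two are realizable.
\end{itemize}

\subsection{}
Let $L$ be a bounded graded poset. An ordering $a_1,\dots,a_s$ of its atoms is a \word{recursive atom ordering} if $L$ has length at most one, or if the following hold.
\begin{enumerate}
\item[(R1)] Each $[a_j,\hat1]$ has a recursive atom ordering that begins with those atoms that cover some $a_i$ with $i<j$.
\item[(R2)] If $i<j$ and $a_i,a_j\le x$, then some $z\le x$ covers both $a_j$ and an $a_k$ with $k<j$.
\end{enumerate}
A \word{recursive coatom ordering} of $L$ is a recursive atom ordering of $L^{\op}$. The poset $L$ is \word{CL-shellable} if and only if it has a recursive atom ordering, and this property passes to intervals \cite{BW}. We call $L$ \word{thin} if every interval of length two has four elements.

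The map $X\mapsto X^0$ identifies the poset of nonnegative covectors with $\cL^{\op}$. The join of two nonnegative covectors is their composition.

\begin{thm}[{\cite[Theorems 4.1.14 and 4.3.5, Section 4.7]{BLSWZ}}]\label{sphere}
The lattice $\cL$ is graded by $\rk$, thin, and CL-shellable. For $F\subsetneq G$ in $\cL$, the order complex of the open interval $(F,G)$ is a PL sphere of dimension $\rk G-\rk F-2$.
\end{thm}

\subsection{}\label{ops}
Besides direct sums and deletions, we need two operations.

Suppose the ground sets of $M_1$ and $M_2$ share a single element, which is not a loop or coloop of either. Their \word{parallel connection} is the oriented matroid whose covectors are the sign vectors that restrict to covectors of both $M_1$ and $M_2$. Its rank is $\rk M_1+\rk M_2-1$. See \cite[Proposition 5]{HN} or \cite[Section 3]{GK}.

Let $e_1,\dots,e_k$ be independent in $M$. The \word{lexicographic extension} by $p=[e_1,\dots,e_k]$ is an oriented matroid $M'$ of the same rank with $M'\setminus p=M$ \cite[Section 7.2]{BLSWZ}. Each cocircuit $X$ of $M$ becomes a cocircuit of $M'$ when $X(p)$ is set to the first nonzero sign among $X(e_1),\dots,X(e_k)$, or to $0$ if there is none. Apply this to the fundamental cocircuits of a basis containing the $e_i$. We find that $\{p,e_1,\dots,e_k\}$ is a circuit, in which the sign of $p$ is opposite to all the others. By orthogonality, every covector $X$ of $M'$ satisfies
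\begin{equation}\label{lex}
X(e_i)=0\text{ for all }i\ne j\quad\Longrightarrow\quad X(p)=X(e_j).
\end{equation}

\subsection{}
A \word{facet} of a tope is a covector that it covers. In a uniform oriented matroid of rank four, each facet has exactly one zero, and a tope is \word{simplicial} if it has exactly four facets. Our source of non-realizable behavior is the following result.

\begin{thm}[Hall \cite{Hall}; see also \cite{KM,GK}]\label{hall}
There is a uniform oriented matroid $R$ of rank $4$ on $13$ elements, with an element $g$ such that no facet of a simplicial tope vanishes at $g$.
\end{thm}

The $20$-element example of \cite{Ric} would serve equally well, at the cost of a larger constant in Theorem \ref{counter}.

\section{Strata of $\cY_M$}\label{strata}
This section proves parts (1) and (2) of Theorem \ref{main}. Within it, we identify $[0,\infty]$ with $[0,1]$ by $t\mapsto t/(1+t)$. For $F\subset E$, let $\chi_F$ be the $0/1$ vector with zero set $F$.

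\begin{lem}\label{order}
The space $\cY_M$ is the order complex of $\cL$, embedded linearly with vertices $\chi_F$. The stratum $\cY^\circ_{FG}$ is the union of the open simplices of the chains with least element $F$ and greatest element $G$.
\end{lem}
\begin{proof}
Each $z\in[0,1]^E$ is, in exactly one way, a convex combination with positive coefficients of $\chi_{F_0},\dots,\chi_{F_k}$ for a chain of subsets $F_0\subsetneq\dots\subsetneq F_k$. The chain consists of the sets $\{e:z_e\le t\}$ for $0\le t<1$, and each coefficient is the length of the corresponding range of $t$. So $z\in\cY_M$ if and only if the chain lies in $\cL$. Moreover, $F_0=\{e:z_e=0\}$ and $F_k=\{e:z_e<1\}$.
\end{proof}

\begin{lem}\label{ball}
For $F\subset G$ in $\cL$, the order complex of $[F,G]$ is a PL ball of dimension $\rk G-\rk F$ with interior $\cY^\circ_{FG}$.
\end{lem}
\begin{proof}
For $F=G$ it is a point. Otherwise it is the join of the edge $\{F,G\}$ with the order complex $\Sigma$ of $(F,G)$, which is a PL sphere by Theorem \ref{sphere}. This join is a PL ball of the stated dimension. Its boundary is the join of the two endpoints of the edge with $\Sigma$, and so consists of the chains that omit $F$ or $G$. Now apply Lemma \ref{order}.
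\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Lemma \ref{order} gives the criterion for nonemptiness. By Lemma \ref{ball}, a nonempty $\cY^\circ_{FG}$ is PL homeomorphic to an open cube, and its closure is the order complex of $[F,G]$. Sorting chains by their endpoints gives (2).

It remains to see that $\cY^\circ_{FG}$ is a component of $Y^\circ_{FG}$. Let $y\in Y^\circ_{FG}$ be positive on $G\setminus F$, and regard it as a point of $[0,\infty]^E$. It has a lift $\tilde y\in[-\infty,\infty]^E$ for which every $s_t(\tilde y)$ is a covector. Since $G$ is acyclic, $s_t(y)=(0^G+^{E\setminus G})\circ s_t(\tilde y)$ is a covector too, so $y\in\cY_M$. Hence $\cY^\circ_{FG}$ is the part of $Y^\circ_{FG}$ that is positive on $G\setminus F$. This part is open and closed, and we have seen that it is connected.
\end{proof}

\section{Topology of $\cY_M$}
We now finish the proof of Theorem \ref{main}.

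\subsection{Proof of Theorem \ref{main}(3) and (4)}
By Lemma \ref{ball} and part (2), each $\cY_{FG}$ is a closed ball with interior $\cY_{FG}^\circ$, and its boundary is a union of strata of smaller dimension. Also $\cY_M=\cY_{\hat0E}$, where $\hat0$ is the least element of $\cL$. This proves (3).

For (4), we return to coordinates in $[0,\infty]$ and iterate the cone construction of \cite[Section 4.2]{HSX}. For each $F\in\cL\setminus\{E\}$, choose a nonnegative vector $w_F\in V$ with zero set $F$. For $y\in\cY_M$, let $\lambda_F(y)\in[0,\infty]$ be the length of the set of $t\ge0$ with $\{e:y_e\le t\}=F$. Then $y_e=\sum_{F\not\ni e}\lambda_F(y)$. Define
\[
\Phi(y)_e=\sum_{F\not\ni e}\lambda_F(y)\,(w_F)_e .
\]
There are constants $c,C>0$ with $cy_e\le\Phi(y)_e\le Cy_e$. So $\Phi$ preserves the zero and infinite coordinates, and its $e$th coordinate is continuous wherever $y_e=\infty$. Where $y_e<\infty$ and $e\notin F$, we have
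\[
\lambda_F(y)=\max\Big(0,\ \min_{f\notin F}y_f-\max_{f\in F}y_f\Big),
\]
with an empty maximum read as $0$. The minimum here is finite, so $\lambda_F$ is continuous at such points. Hence $\Phi$ is continuous.

Next we recover $y$ from $\Phi(y)$. Let $G$ be the set of finite coordinates. On $G$ we have $\Phi(y)=\sum_i\lambda_iw_{F_i}$, where $F_1\subsetneq\dots\subsetneq F_k$ are the flats $F\subsetneq G$ with $\lambda_F(y)>0$, and $\lambda_i=\lambda_{F_i}(y)$. The zero set of this vector in $G$ is $F_1$. The number $\lambda_1$ is the largest multiple of $w_{F_1}$ that can be subtracted while staying nonnegative on $G$. Subtracting and repeating determines all the $F_i$ and $\lambda_i$, so $\Phi$ is injective.

The same subtraction procedure writes any point of $V\cap\R^E_{\ge0}$ as a positive combination of the $w_F$ along a chain. So $\Phi$ maps the finite points of $\cY_M$ onto $V\cap\R_{\ge0}^E$. Finite points are dense in $\cY_M$, since replacing each $y_e$ by $\min(y_e,n)$ preserves $\cY_M$. As $\cY_M$ is compact, $\Phi$ is a homeomorphism onto $\cY_V$. \qed

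\subsection{Shellings}
We use the recursive notion of shelling from \cite{Bj}, as in \cite[Section 4.1]{HSX}. A regular CW sphere is shellable if and only if its face poset, with a least and a greatest element adjoined, has a recursive coatom ordering \cite{BW,Bj}. A ball with one maximal cell is shellable if and only if its boundary is.

For a lattice $L$, let $\Int(L)$ be the set of its closed intervals together with $\emptyset$, ordered by inclusion.

\begin{lem}\label{int}
Let $L$ be a graded lattice of positive length, with a recursive atom ordering $F_1,\dots,F_s$ and a recursive coatom ordering $G_1,\dots,G_t$. Then
\[
[F_1,\hat1],\dots,[F_s,\hat1],\ [\hat0,G_1],\dots,[\hat0,G_t]
\]
is a recursive coatom ordering of $\Int(L)$.
\end{lem}
\begin{proof}
We induct on the length of $L$, the case of length one being clear. Every interval of $L$ has recursive orderings of both its atoms and its coatoms.

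Consider $[F_j,\hat1]$. The coatoms of $\Int([F_j,\hat1])$ that lie in an earlier term of the list are the $[F',\hat1]$, where $F'$ covers $F_j$ and some $F_i$ with $i<j$. By (R1) for $L$ and induction, these begin a recursive coatom ordering of $\Int([F_j,\hat1])$. An interval contained in both $[F_j,\hat1]$ and an earlier $[F_i,\hat1]$ is contained in $[F_i\vee F_j,\hat1]$. By (R2) for $L$, it is contained in one of the $[F',\hat1]$.

Now consider $[\hat0,G_j]$. The coatoms of $\Int([\hat0,G_j])$ that lie in an earlier term are of two kinds: all $[F,G_j]$ with $F$ an atom, and the $[\hat0,G']$ with $G'$ covered by $G_j$ and some earlier $G_i$. By (R1) for $L^{\op}$ and induction, they begin a recursive coatom ordering. A subinterval of $[\hat0,G_j]$ that omits $\hat0$ lies in a coatom of the first kind. One that contains $\hat0$ and lies in an earlier term lies in a coatom of the second kind, by (R2) for $L^{\op}$.
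\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(5)]
We may assume that $\cL$ has positive length. By part (2), $\cY_M$ is shellable if and only if $\Int(\cL)$ has a recursive coatom ordering. The elements of $\Int(\cL)$ that contain $\hat0$ form an interval isomorphic to $\cL$. So if $\cY_M$ is shellable, then $\cL^{\op}$ is CL-shellable. The converse follows from Theorem \ref{sphere} and Lemma \ref{int}.
\end{proof}

\section{Failure of shellability}
This section proves Theorem \ref{counter}. We need only a weak consequence of shellability, similar to the good orientations of Kalai \cite{Kal}.

Call two atoms of a graded lattice \word{adjacent} if their join has rank two. In a thin lattice, two atoms are not adjacent if a third atom lies below their join. A linear order on the atoms is \word{connected} if, for every element $W$, each atom below $W$ except the first is adjacent to an earlier atom below $W$. In that case every initial segment of the atoms below $W$ spans a connected graph.

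Recursive atom orderings are connected, by (R2). A connected order restricts to a connected order on each lower interval. We will construct an oriented matroid whose lattice of nonnegative covectors has no connected order.

\subsection{Lawrence lifts}
A \word{framed} oriented matroid is a loopless oriented matroid $A$ on a set $E_A$, together with a basis $P_A$. Put $H_A=E_A\setminus P_A$. Let $\cF(A)$ be the set of vectors
\[
W\in\{0,+\}^{P_A}\times\{0,+,-,*\}^{H_A}
\]
for which some covector of $A$, called a \word{witness}, agrees with $W$ at every coordinate where $W$ is not $*$. Order $\cF(A)$ coordinatewise by $0<+<*$ and $0<-<*$.

For $h\in H_A$, the \word{star} $\sigma_h\in\cF(A)$ has $*$ at $h$ and zeros elsewhere. A \word{vertex} is a cocircuit of $A$ that is nonnegative on $P_A$. For $p\in P_A$, the \word{corner} $u_p$ is the unique vertex that vanishes on $P_A\setminus p$.

\begin{lem}\label{lift}
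The poset $\cF(A)$ is isomorphic to the lattice of nonnegative covectors of an acyclic oriented matroid $\Lambda(A)$ of rank $|E_A|$. Joins in $\cF(A)$ are computed coordinatewise, and its atoms are the stars and the vertices.
\end{lem}
\begin{proof}
This is Lawrence's construction, applied to the elements of $H_A$. For each $h\in H_A$, take the parallel connection along $h$ with the oriented matroid of the plane $\{(\alpha-\beta,\alpha,\beta)\}$, whose elements we call $h,h',h''$. Then delete $H_A$, and call the result $\Lambda(A)$. Each connection raises the rank by one, and the deletion does not lower it.

The signs $(0,0)$, $(+,0)$ and $(0,+)$ on $(h',h'')$ force the signs $0$, $+$ and $-$ on $h$, respectively. The signs $(+,+)$ allow any sign on $h$. Encoding these four pairs as $0,+,-,*$ gives the isomorphism, and takes composition to the coordinatewise join. The vector $+^{P_A}{*}^{H_A}$ has a witness because $P_A$ is a basis, so $\Lambda(A)$ is acyclic.

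Each $\sigma_h$ is an atom, since no nonzero covector vanishes on $P_A$. Any element with a $*$ lies above a star. The remaining elements are the covectors that are nonnegative on $P_A$, and the minimal nonzero ones are the vertices.
\end{proof}

In particular, $\cF(A)$ is a thin graded lattice.

\begin{zb}
Let $A$ be realized by $\{(x_1,x_2,x_1-x_2)\}$, with $P_A=\{1,2\}$. Then $\cF(A)$ is the face lattice of a quadrilateral, with atoms $(+,0,+)$, $(+,+,0)$, $(0,+,-)$ and $\sigma_3$ in cyclic order. A connected order cannot begin with two opposite atoms.
\end{zb}

\begin{lem}\label{segment}
Let $X',X''$ be vertices whose common zero set $L$ has corank two. Realize $A/L$ by a plane $V\subset\R^{E_A}$, and write $X'=s(v')$ and $X''=s(v'')$ with $v',v''\in V$. The vertices below $X'\vee X''$ are exactly the cocircuits $s(\alpha v'+\beta v'')$ with $\alpha,\beta\ge0$. If they are listed as $X'=X_0,\dots,X_m=X''$ in order of increasing $\beta/\alpha$, then $X_i$ and $X_j$ are not adjacent for $|i-j|\ge2$.
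\end{lem}
\begin{proof}
These cocircuits are vertices and lie below $X'\vee X''$. Conversely, a vertex below $X'\vee X''$ vanishes on $L$, so it equals $s(\alpha v'+\beta v'')$ for some real $\alpha,\beta$. Looking at a coordinate where $X'$ vanishes and $X''$ does not, we find $\beta\ge0$. Likewise $\alpha\ge0$. Finally, if $i<k<j$, then $X_k\le X_i\vee X_j$, so $X_i$ and $X_j$ are not adjacent.
\end{proof}

The next lemma is a form of convexity.

\begin{lem}\label{convex}
In a connected order on $\cF(A)$, if all corners precede all stars, then all vertices precede all stars.
\end{lem}
\begin{proof}
Call an atom \emph{early} if it precedes every star. We show that a vertex $X$ is early by induction on the number of elements of $P_A$ at which it is nonzero. If this number is one, then $X$ is a corner.

Otherwise $P_A\cap X^0$ has corank at least two, so there is a flat $L$ of corank two with $P_A\cap X^0\subset L\subset X^0$. Realize $A/L$ by a plane $V$, and write $X=s(v)$. The cone
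\[
\{w\in V:w_p\ge0\text{ for all }p\in P_A\}
\]
contains no line, because $P_A$ is a basis. It has $v$ in its interior, because each $p\in P_A$ either lies in $L$ or has $v_p>0$. So the cone has two boundary rays, and each vanishes at an element of $P_A\setminus L$. Their sign vectors $X',X''$ are vertices with fewer nonzero coordinates in $P_A$ than $X$. By induction, both are early.

List the vertices below $X'\vee X''$ as $X_0,\dots,X_m$, as in Lemma \ref{segment}; one of them is $X$. The early atoms below $X'\vee X''$ form an initial segment, so they span a connected graph. They include $X_0$ and $X_m$, and they include no star. Since only consecutive $X_i$ can be adjacent, every $X_i$ is early.
\end{proof}

We also need to recognize one lattice $\cF(A)$ inside another. Let $A$ and $B$ be framed, with $P_A\subset P_B$ and $H_A\subset H_B$. Suppose each $e\in E_B\setminus E_A$ is given an element $p(e)\in P_A$ and a sign $\epsilon(e)\in\{-,0,+\}$, with $\epsilon(e)\ne-$ when $e\in P_B$. Extend a vector $W$ on $E_A$ to a vector $\phi(W)$ on $E_B$ by
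\[
\phi(W)(e)=\epsilon(e)\,W(p(e)).
\]
We say that $A$ is a \word{face} of $B$ if $\phi$ maps $\cC(A)$ onto the set of covectors of $B$ that vanish at every $e$ with $\epsilon(e)=0$.

\begin{lem}\label{face}
If $A$ is a face of $B$, then $\phi$ is an isomorphism from $\cF(A)$ onto a lower interval of $\cF(B)$, and $\phi(\sigma_h)=\sigma_h$ for $h\in H_A$.
\end{lem}
\begin{proof}
If $X$ is a witness for $W\in\cF(A)$, then $\phi(X)$ is a witness for $\phi(W)$. So $\phi$ is an order embedding of $\cF(A)$ into $\cF(B)$, and it fixes the stars. Suppose $U\in\cF(B)$ lies below $\phi(+^{P_A}{*}^{H_A})$. Then $U$ has no $*$ outside $H_A$, and it vanishes where $\epsilon$ does. Any witness for $U$ therefore has the form $\phi(X)$ with $X\in\cC(A)$. It follows that $U|_{E_A}\in\cF(A)$ and $U=\phi(U|_{E_A})$.
\end{proof}

\subsection{The building block}
Let $R$ and $g$ be as in Theorem \ref{hall}, and let $K$ be the set of the other $12$ elements. Let $S$ be the nonempty set of cocircuits of $R$ that are positive at $g$.

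Choose distinct $a_1,a_2,a_3\in K$. Put $p_0=g$, and successively extend $R$ by $p_i=[g,a_i]$ for $i=1,2,3$. Call the result $N$. Since $\{g,a_i,p_i\}$ is a circuit, $P=\{p_0,p_1,p_2,p_3\}$ is a basis, which we take as the frame. Thus $H_N=K$. Each member of $S$ extends to a cocircuit of $N$ that is positive on all of $P$. In this way we regard $S$ as a set of vertices of $N$.

\begin{lem}\label{square}
For each $X\in S$ there are $X',X''\in S$ and $a\in K$ such that $X'\vee X''=X\vee\sigma_a$ in $\cF(N)$, and the atoms below this element are exactly the four distinct atoms $X'$, $X$, $X''$ and $\sigma_a$.
\end{lem}
\begin{proof}
We first work in $R$. By uniformity, $X^0$ is a three-element subset of $K$. For $a\in X^0$, the cocircuits that vanish on $X^0\setminus a$ are those of a rank two contraction, so they are arranged around a circle. Consider the two neighbors of $X$ on this circle. They have opposite nonzero signs at $a$. Each vanishes at exactly one element outside $X^0$, and these two elements are different. At all other elements, each neighbor agrees with $X$. So a neighbor either lies in $S$ or vanishes at $g$.

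We claim that, for some $a\in X^0$, both neighbors lie in $S$. If not, choose for each $a\in X^0$ a neighbor $Z_a$ that vanishes at $g$. Put $Q=X^0\cup g$, a basis. Each of the four cocircuits $X$ and $Z_a$ is nonzero at exactly one element of $Q$, a different one for each. Outside $Q$ they all agree and are nonzero. After reorienting, we may assume that all four are nonnegative. Their composition is then the positive tope $T$.

For $e\notin Q$, orthogonality with these four cocircuits shows that in the circuit on $Q\cup e$, the sign of $e$ is opposite to all the others. Hence a nonnegative covector that vanishes at $e$ vanishes on $Q$, and so is zero. Thus every facet of $T$ has its zero in $Q$. Conversely, composing three of the four cocircuits gives a facet that vanishes at any prescribed element of $Q$. So $T$ is simplicial and has a facet vanishing at $g$. This contradicts Theorem \ref{hall} and proves the claim.

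Fix such an $a$, let $X',X''\in S$ be the two neighbors, and return to $N$. All three vertices are positive on $P$. So $X'\vee X''$ has $*$ at $a$ and agrees with $X$ elsewhere, which means that it equals $X\vee\sigma_a$. The only star below it is $\sigma_a$. The common zero set of $X'$ and $X''$ is $X^0\setminus a$, which has corank two. In the notation of Lemma \ref{segment}, when $\alpha,\beta>0$ the vector $s(\alpha v'+\beta v'')$ agrees with $X$ away from $a$. It is a cocircuit only if it vanishes at $a$, and then it equals $X$.
\end{proof}

\begin{prop}\label{block}
In every connected order on $\cF(N)$,
\begin{enumerate}
\item some member of $S$ precedes some star, and
\item some star precedes some corner.
\end{enumerate}
\end{prop}
\begin{proof}
For $X\in S$, take $X'$, $X''$ and $a$ as in Lemma \ref{square}, and put $W=X'\vee X''=X\vee\sigma_a$. Four atoms lie below $W$, so neither $\{X',X''\}$ nor $\{X,\sigma_a\}$ is an adjacent pair. Hence neither pair can be the first two atoms below $W$.

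If (1) fails, let $X$ be the first member of $S$. Then $\sigma_a$ and $X$ are the first two atoms below $W$, a contradiction.

If (2) fails, then all of $S$ precedes all stars, by Lemma \ref{convex}. Let $X$ be the last member of $S$. Then $X'$ and $X''$ are the first two atoms below $W$, again a contradiction.
\end{proof}

\subsection{Forbidding one order}
Take four further copies $N_0,\dots,N_3$ of $N$. Write $E_i$, $P_i$, $K_i$ and $S_i$ for the ground set of $N_i$ and its copies of $P$, $K$ and $S$. Identify the copy of $g$ in $N_i$ with the element $p_i$ of $N$, and let $D$ be the resulting iterated parallel connection. Its covectors are the sign vectors that restrict to covectors of $N$ and of every $N_i$.

The oriented matroid $D$ has rank $16$. The set $P_D=P_0\cup\dots\cup P_3$ has $16$ elements and contains $P$, and only the zero covector vanishes on it. So it is a basis, which we take as the frame. Then
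\[
H_D=K\sqcup K',\qquad K'=K_0\sqcup\dots\sqcup K_3,\qquad |H_D|=60.
\]

\begin{prop}\label{twolevel}
No connected order on $\cF(D)$ places all stars indexed by $K'$ before all stars indexed by $K$.
\end{prop}
\begin{proof}
Suppose there is such an order. Write $u_i$ for the corner of $N$ at $p_i$.

First, each $N_i$ is a face of $D$. Indeed, consider a covector of $D$ that vanishes on $E_j$ for all $j\ne i$. Its restriction to $N_i$ is an arbitrary covector. Its restriction to $N$ is $0$ or $\pm u_i$, according to its sign at $p_i$. So we may take $\epsilon=0$ on these $E_j$, and $\epsilon(h)=u_i(h)$ and $p(h)=p_i$ for $h\in K$. Call the resulting map $\phi_i$.

By Lemma \ref{face}, our order restricts to a connected order on $\cF(N_i)$. By Proposition \ref{block}(1), there is $X_i\in S_i$ such that $\phi_i(X_i)$ precedes a star indexed by $K_i$. Hence $\phi_i(X_i)$ precedes every star indexed by $K$.

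Second, the choice of $X_0,\dots,X_3$ makes $N$ a face of $D$. Indeed, consider a covector of $D$ that vanishes on every $X_i^0$. Its restriction to $N$ is an arbitrary covector. Since $X_i(p_i)=+$, its restriction to $N_i$ is $0$ or $\pm X_i$, according to its sign at $p_i$. So we may take $\epsilon(e)=X_i(e)$ and $p(e)=p_i$ for $e\in E_i\setminus p_i$. These signs are positive on $P_i$, as required. Call the resulting map $\phi$.

Now $\phi(u_i)=\phi_i(X_i)$. Both vectors equal $u_i$ on $N$, equal $X_i$ on $N_i$, and vanish on the other $N_j$. Therefore, in the connected order induced on $\cF(N)$ through $\phi$, all corners precede all stars. This contradicts Proposition \ref{block}(2).
\end{proof}

\subsection{Proof of Theorem \ref{counter}}
Let $H=\{1,\dots,60\}$. For each $12$-element subset $J\subset H$, take a copy $D_J$ of $D$, with frame $P_J$. Choose a bijection $h\mapsto h_J$ from $H$ to the elements of $D_J$ outside $P_J$ that sends $J$ to the copy of $K$. Fix an ordering $J_1,\dots,J_n$ of these subsets, where $n=\binom{60}{12}$.

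Start with $\bigoplus_JD_J$. For each $h\in H$ in turn, make the lexicographic extension by
\[
h=[h_{J_1},\dots,h_{J_n}].
\]
The listed elements are independent, since they are non-loops in different summands. Call the result $\tilde B$. Delete all the $h_J$ to obtain $B$, and frame $B$ by $\bigsqcup_JP_J$. Then $H_B=H$.

Fix $J$. A covector $X$ of $\tilde B$ that vanishes on $P_{J'}$ for all $J'\ne J$ vanishes on all of those summands. By \eqref{lex}, it satisfies $X(h)=X(h_J)$ for every $h\in H$. Conversely, every covector of $D_J$, extended by zero to the direct sum, extends further to such an $X$. So after relabeling $h_J$ as $h$, the framed oriented matroid $D_J$ is a face of $B$, with $\epsilon$ identically zero.

Suppose $\cF(B)$ has a connected order. Let $J$ index the last $12$ of its $60$ stars. By Lemma \ref{face}, the order restricts to a connected order on $\cF(D_J)$. There the stars indexed by the copy of $K$ come after all the other stars, which contradicts Proposition \ref{twolevel}.

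Hence $\cF(B)$ has no connected order, and so it has no recursive atom ordering. By Lemma \ref{lift}, $\cF(B)$ is the lattice $\cL^{\op}$ of the acyclic oriented matroid $M=\Lambda(B)$, whose rank is $16\binom{60}{12}+60$. Adding a coloop preserves acyclicity, raises the rank by one, and keeps the old $\cL^{\op}$ as a lower interval of the new one. This gives examples in all larger ranks. The boundary of the matroid polytope is not shellable because $\cL$ has no recursive coatom ordering, and $\cY_M$ is not shellable by Theorem \ref{main}(5). \qed

\begin{proof}[Proof of Corollary \ref{dual}]
Let $M$ be as in Theorem \ref{counter}. The lattice $\cC(M)\cup\{\hat1\}$ is the face lattice of the cell decomposition in question, which is a shellable PL sphere \cite[Theorem 4.3.3]{BLSWZ}. A shelling of the dual decomposition would give a recursive atom ordering of this lattice. The interval $[0,+^E]\cong\cL^{\op}$ would then be CL-shellable, a contradiction.
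\end{proof}

\begin{rmk}
The proof excludes more than recursive shellings. Since $\cL^{\op}$ has no connected order, the facets of our matroid polytope cannot even be ordered so that each one after the first meets the union of its predecessors in a nonempty union of ridges.
\end{rmk}

\begin{rmk}
We have not optimized the rank, and we do not know the least rank of a counterexample. It is at least $5$, since in smaller rank $\cL$ is the face lattice of a convex polytope by Steinitz's theorem. Our examples are also not uniform, and the argument does not decide whether every simplicial matroid polytope is shellable.
\end{rmk}

\end{document}
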